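\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Uniqueness of the Infinite Cluster without Finite Presentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini and Schramm asked in 1996 whether Bernoulli percolation on a one-ended transitive graph has a unique infinite cluster when $p$ is close to $1$. Babson and Benjamini showed that it does for Cayley graphs of finitely presented groups. We prove that $p_u<1$ for every Cayley graph of every one-ended torsion-free group, with no assumption on the presentation. The same holds for every one-ended group with no infinite locally finite subgroup, and for every one-ended group with no non-abelian free subgroup. The probabilistic ingredient is a bound valid for all one-ended quasi-transitive graphs $X$. Let $X_n$ be the largest cover of $X$ in which closed walks of length at most $2^n$ stay closed, and let $k_n$ be the least number of edges that separate two ends of $X_n$. Then $p_u(X)\le 1-2^{-11-\sum_{n\ge3}1/k_n}$. The algebraic ingredient is an analogue of the Scott--Delzant lemma for splittings over finite subgroups.
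\end{abstract}

\section{Introduction}

A basic theorem of Aizenman, Kesten and Newman \cite{AKN} says that Bernoulli percolation on $\Z^d$ has at most one infinite cluster. The argument of Burton and Keane \cite{BK} (see also \cite{GKN}) extends this to all amenable transitive graphs. On a nonamenable graph there can be infinitely many infinite clusters, which led Benjamini and Schramm \cite{BS} to introduce the \textbf{uniqueness threshold}
\[
p_u(X)=\inf\{p:\text{Bernoulli-$p$ bond percolation on $X$ has exactly one infinite cluster a.s.}\}.
\]
If deleting finitely many edges from a quasi-transitive graph can leave two infinite components, then $p_u=1$ \cite[Chapter 7]{LP}. An infinite graph in which this is impossible is called \textbf{one-ended}. Benjamini and Schramm asked whether every one-ended quasi-transitive graph has $p_u<1$ \cite[Question 3]{BS}. The question accompanies their conjecture that $p_c<1$ under superlinear growth, proved in \cite{DGRSY}, and their conjecture that $p_c<p_u$ under nonamenability, a proof of which appeared recently \cite{OpenAI}.

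\medskip

The main general result on the question is the following.

\begin{thm}[Babson and Benjamini \cite{BB}]
Every Cayley graph of a one-ended, finitely presented group has $p_u<1$.
\end{thm}

The reason is that if all defining relations have length at most $L$, then every minimal cut in the Cayley graph is connected up to jumps of length $L/2$, so that a Peierls argument applies. Tim\'ar \cite{Timar} gave a short proof of this connectivity property and showed that it can fail without finite presentation.

\medskip

The same property is used by Contreras, Martineau and Tassion \cite{CMT} on graphs of polynomial growth. To make their methods uniform in the graph, as needed for the proof of Schramm's locality conjecture \cite{Locality}, Easo and Hutchcroft \cite{EH} studied a group through the finitely presented groups obtained by imposing its relations one dyadic scale at a time. They proved that once polynomial growth has been witnessed, new relations appear on only boundedly many scales. In a general group, however, new relations may appear on every scale.

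\subsection{Uniqueness without finite presentation}

In this paper we study the same sequence of groups with no growth hypothesis. We show that finite presentation can be removed from the Babson--Benjamini theorem for all torsion-free groups, and for many others. Recall that a group is \textbf{locally finite} if its finitely generated subgroups are finite.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated one-ended group that satisfies at least one of the following conditions.
\begin{enumerate}
\item $G$ has no infinite locally finite subgroup.
\item $G$ has no non-abelian free subgroup.
\item Every isometric action of $G$ on an $\R$-tree has a global fixed point.
\end{enumerate}
Then $p_u(\Cay(G,S))<1$ for every finite generating set $S$ of $G$.
\end{thm}

The first condition holds whenever the finite subgroups of $G$ have bounded order. It therefore covers all virtually torsion-free groups, including all finitely generated linear groups in characteristic zero. Together with Stallings' theorem, it gives a complete answer in the torsion-free case: \emph{an infinite, finitely generated, torsion-free group has $p_u<1$ if and only if it is neither $\Z$ nor a non-trivial free product.}

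\medskip

The probabilistic part of the proof needs no group structure. Given a graph $X$, let $X_n$ be its cover associated to the normal subgroup of $\pi_1(X)$ generated by the closed walks of length at most $2^n$. Let $k_n$ be the least number of edges whose deletion from $X_n$ leaves at least two infinite components, with $k_n=\infty$ if no finite set of edges does so. We use the convention $1/\infty=0$.

\begin{thm}[A uniform bound on the uniqueness threshold]\label{thm:uniform}
Every connected, locally finite, one-ended, quasi-transitive graph $X$ satisfies
\[
p_u(X)\le 1-2^{-11-\sum_{n\ge3}1/k_n}.
\]
\end{thm}

One-endedness alone forces $k_n\to\infty$ (see Remark~\ref{rem:kn}). Theorem~\ref{thm:uniform} asks only that this divergence be slightly faster than logarithmic in the length $2^n$. The bound does not involve the degree of $X$, and it does not require the sequence $X_n$ to stabilize. Here is a sample consequence, which applies to infinite Burnside groups with any finite generating set.

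\begin{corollary}\label{cor:torsion}
Let $G$ be an infinite group with finite generating set $S$. If $s$ and $st$ have order at most $m$ for all $s,t\in S$, then $p_u(\Cay(G,S))\le 1-2^{-10}/m$.
\end{corollary}

\begin{remark}
Replace each edge of $\Z^2$ by a path of length $2^m$, where $m\ge1$. Theorem~\ref{thm:uniform} gives $1-p_u\ge 2^{-m-10}$, while the true value is $1-2^{-2^{-m}}\le 2^{-m}$. The bound is thus sharp up to a constant factor on these graphs.
\end{remark}

We now state the algebraic part. Following \cite{EH}, let $R_n$ be the set of elements of length at most $2^n$ in the kernel of $F_S\to G$, and put $G_n=F_S/\ncl{R_n}$. We say that $(G,S)$ is \textbf{elliptically presented on scale $n$} if, whenever $G_n$ acts on a tree without inversions, with finitely many orbits and with finite edge stabilizers, the kernel of $G_n\to G$ is generated by elements that fix a vertex. A finitely presented group has this property on all large scales, because the kernel is trivial. The property turns out to be all that percolation needs from finite presentation.

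\begin{thm}\label{thm:algebra}
Let $G$ be a group with finite generating set $S$. If $G$ has no infinite locally finite subgroup, then $(G,S)$ is elliptically presented on all but finitely many scales.
\end{thm}

\begin{remark}
We do not claim that the hypotheses of Theorem~\ref{thm:main} can be dropped. For groups that satisfy none of them, and for transitive graphs that are not Cayley graphs, we obtain only the criterion of Theorem~\ref{thm:uniform}. Theorem~\ref{thm:algebra} is not effective, so Theorem~\ref{thm:main} comes with no explicit bound on $p_u$.
\end{remark}

\medskip

\noindent\textbf{Other previous results.} Apart from finitely presented groups, $p_u<1$ was known for Kazhdan groups and wreath products \cite{LS}, for direct products of infinite graphs, and for amenable one-ended graphs \cite{DGRSY}; see the discussion in \cite{HT}. Kazhdan groups satisfy the third condition of Theorem~\ref{thm:main}. Easo, Severo and Tassion \cite{EST} bound the number of \emph{finite} minimal cutsets in great generality, whereas uniqueness requires control of infinite ones.

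On the algebraic side, Scott \cite{Scott} and Delzant (see \cite{Swarup}) showed that a finitely generated freely indecomposable group has a finitely presented cover all of whose intermediate quotients are freely indecomposable. Guirardel \cite{Guirardel} extended this to splittings whose edge groups do not grow along the sequence of covers. These results do not suffice here even when $G$ is torsion-free, at least not directly, since the groups $G_n$ may have torsion. Dunwoody \cite{Folding} proved that finitely generated groups with no infinite locally finite subgroup are accessible. His theorem concerns splittings of $G$ itself, but the hypothesis of Theorem~\ref{thm:algebra} and our use of folds and oriented forests follow his work. The covers $X_n$ have been studied for other purposes in \cite{DJKK}.

\medskip

\noindent\textbf{About the proof.} Two infinite clusters are separated by an infinite minimal cut consisting of closed edges. We explore such a cut one edge at a time. The set found so far is not a cut, so some cycle meets it an odd number of times, and this cycle must contain another edge of the cut. For parity checks of bounded length, this exploration appears in work of Dumer, Kovalev and Pryadko on error-correcting codes \cite{DKP}. Our cycles have unbounded length, and the key point is to always use the \emph{shortest} one available. If a long cycle is needed at two different times, then the edges found in between form a finite set that no short cycle can tell from a cut. When such ``false cuts'' are large, long cycles are rarely needed and the exploration has bounded entropy per step.

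A doubling argument, similar in spirit to the multiscale decomposition in \cite{BH}, then shows that it is enough to control the false cuts that fit inside a small ball. These two steps make up Section~\ref{sec:explore}. A false cut inside a small ball lifts to a finite cut between ends of $X_n$, which in the Cayley case comes from a splitting of $G_n$. We analyse these splittings in Section~\ref{sec:algebra} and combine the two halves in Section~\ref{sec:wrap}.

\section{Background on cuts and group splittings}

This section fixes terminology and collects the standard results that we use.

\subsection{Cuts, cocycles and covers}

Throughout, $X$ is a connected, locally finite, simple graph. We write $B(x,r)$ for the ball of radius $r$ about $x$. A set of edges \emph{lies in} a ball if all of its endpoints do.

For a set of vertices $U$, let $\partial U$ be the set of edges with exactly one endpoint in $U$. A \textbf{cut} is any set of this form; it may be empty or infinite. A set of edges is a cut if and only if it meets every cycle in an even number of edges. A \textbf{bond} is a cut $\partial U$ for which $U$ and its complement are both non-empty and connected. No non-empty proper subset of a bond is a cut.

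An \textbf{$n$-cocycle} is a set of edges that meets every cycle of length at most $2^n$ evenly. A \textbf{false cut on scale $n$} is a finite $n$-cocycle that is not a cut. For $n\ge3$ we call it \textbf{local} if it lies in a ball of radius $2^{n-3}$. With $\min\emptyset=\infty$, define
\begin{align*}
\kappa_n&=\min\{|P|:P\text{ is a false cut on scale }n\} &&(n\ge0),\\
h_n&=\min\{|P|:P\text{ is a local false cut on scale }n\} &&(n\ge3).
\end{align*}

The covering $\pi:X_n\to X$ is regular, and two properties follow from its definition. First, distinct vertices in the same fibre are at distance greater than $2^n$. Second, the cycles of length at most $2^n$ span the cycle space of $X_n$, so every $n$-cocycle in $X_n$ is a cut. If $X=\Cay(G,S)$ and $n\ge3$, then $X_n=\Cay(G_n,S)$ and the deck group is the kernel of $G_n\to G$, acting by left multiplication.

\begin{lemma}\label{lem:lift}
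Let $n\ge3$ and let $P$ be a local false cut on scale $n$. There is a set $D$ of vertices of $X_n$ such that $\pi$ maps $\partial D$ bijectively onto $P$. Both $D$ and its complement are infinite. In particular, $h_n\ge k_n$.
\end{lemma}

\begin{proof}
Suppose that $P$ lies in $B(x,r)$, where $r=2^{n-3}$. The preimage of this ball is the union of the balls of radius $r$ about the lifts of $x$. These are at mutual distance greater than $6r$, and each maps isomorphically onto $B(x,r)$. Let $\hat P$ be the copy of $P$ in one of them. A cycle of length at most $8r$ that meets $\hat P$ meets no other copy, and it projects injectively to a cycle of $X$. It therefore meets $\hat P$ evenly. Hence $\hat P$ is an $n$-cocycle, so $\hat P=\partial D$ for some $D$.

If $D$ were finite, we could write $\hat P=\sum_{y\in D}\partial\{y\}$ modulo $2$. Projecting would give $P=\sum_{y\in D}\partial\{\pi(y)\}$, which is a cut. The same applies to the complement of $D$. Deleting $\hat P$ from $X_n$ leaves finitely many components, so at least two of them are infinite.
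\end{proof}

\begin{remark}\label{rem:kn}
If $X$ is one-ended and quasi-transitive then $k_n\to\infty$. Otherwise, take optimal cuts of bounded size in the graphs $X_n$, translate them to pass near a base point, and take a subsequential local limit. The limit is a non-empty finite cut of $X$, so it bounds a finite set. For large $n$ in the subsequence it can then be removed from the optimal cut, a contradiction. We will not use this remark.
\end{remark}

\subsection{Splittings over finite subgroups}

A \textbf{splitting} of a finitely generated group $\Gamma$ will always mean an action on a simplicial tree $T$ without inversions, with finitely many orbits, and with \emph{finite} edge stabilizers. The tree may be a single point. By Bass--Serre theory, a splitting is the same as a decomposition of $\Gamma$ as a finite graph of groups with finite edge groups, and we use both descriptions. An element or subgroup is \textbf{elliptic} if it fixes a vertex. Two splittings are \textbf{equivalent} if they have the same elliptic subgroups. The following facts are standard \cite{Serre,DD,BF}.

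\begin{itemize}
\item[(S1)] Finite subgroups are elliptic. If $S$ is a finite generating set, and $s$ and $st$ are elliptic for all $s,t\in S$, then $\Gamma$ is elliptic.
\item[(S2)] Vertex stabilizers are finitely generated. The infinite ones are exactly the infinite maximal elliptic subgroups, so they are the same for equivalent splittings.
\item[(S3)] A finitely generated subgroup $\Delta$ preserves a subtree on which it has finitely many orbits. The elliptic subgroups of this \textbf{induced splitting} are the subgroups of $\Delta$ that are elliptic in $T$.
\item[(S4)] Given a splitting of a vertex group, we may \textbf{refine} the graph of groups by substituting that splitting for the vertex. This is possible because the incident edge groups are finite, hence elliptic.
\item[(S5)] If $K\triangleleft\Gamma$ is generated by elliptic elements, then $K\backslash T$ is a splitting of $\Gamma/K$. Its stabilizers are the images of the stabilizers in $T$.
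\item[(S6)] Let $f$ be an equivariant map, taking edges to edges, from $T$ to a tree on which $\Gamma$ acts without inversions. Suppose that $e_1$ and $e_2$ share a vertex and $f(e_1)=f(e_2)$. Identifying $ge_1$ with $ge_2$ for every $g\in\Gamma$ produces a tree through which $f$ factors. This operation is called a \textbf{fold}.
\end{itemize}

An edge of a graph of groups is \textbf{collapsible} if it is not a loop and its group is the whole group of one of its endpoints. Contracting it absorbs that endpoint into the other one, changes no remaining group, and gives an equivalent splitting. A splitting is \textbf{reduced} if it has no collapsible edge. Every splitting can be made reduced by a sequence of collapses.

\begin{thm}\label{thm:background}
Let $\Gamma$ be a finitely generated group.
\begin{enumerate}
\item \textup{(Stallings \cite{Stallings})} If $\Gamma$ has more than one end, then it has a splitting in which it is not elliptic.
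\item \textup{(Dunwoody \cite{Dunwoody})} If $\Gamma$ is finitely presented, then it has a splitting in which every vertex group is finite or one-ended.
\item \textup{(Forester \cite[Theorem 1.1]{Forester})} Any two cocompact $\Gamma$-trees with the same elliptic subgroups are related by a finite sequence of collapses of collapsible edges and inverses of such collapses.
\end{enumerate}
\end{thm}

We need the following known consequence; compare \cite[Section 7]{GL}.

\begin{lemma}\label{lem:invariance}
Equivalent reduced splittings have quotient graphs with the same first Betti number. They also have the same conjugacy classes of vertex groups and of edge groups, counted with multiplicity.
\end{lemma}

\begin{proof}
Suppose that $\Gamma_x\le\Gamma_y$ for distinct vertices $x,y$ of a reduced splitting, and let $e=\{x,x'\}$ be the first edge from $x$ towards $y$. Then $\Gamma_x=\Gamma_e$ is finite and $e$ projects to a loop. Thus $x'$ is in the orbit of $x$, and comparing orders gives $\Gamma_{x'}=\Gamma_x$. By induction, $y$ is in the orbit of $x$ and $\Gamma_y=\Gamma_x$. The vertices of the quotient graph therefore correspond bijectively to the conjugacy classes of maximal elliptic subgroups, which proves the claim about vertex groups.

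A collapse preserves the Betti number, and it removes one vertex and one edge that carry the same group. The other two claims now follow from Forester's theorem.
\end{proof}

\section{Exploring bonds with short cycles}\label{sec:explore}

This section contains all of the probability in the paper. Its goal is the following theorem, which assumes no symmetry.

\begin{thm}\label{thm:peierls}
Let $X$ be a connected, locally finite graph for which $\mu:=2^{11+\sum_{n\ge3}1/h_n}$ is finite.
\begin{enumerate}
\item For every edge $e$ and integer $t\ge1$ there is a family of at most $\mu^t$ sets of $t$ edges such that every bond that contains $e$ and has at least $t$ edges contains a member of the family.
\item If $X$ is one-ended and contains a bi-infinite geodesic, then Bernoulli-$p$ bond percolation on $X$ has exactly one infinite cluster almost surely for every $p>1-1/\mu$.
\end{enumerate}
\end{thm}

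We first prove the counting statement in terms of the numbers $\kappa_n$.

\begin{prop}[Shortest-cycle exploration]\label{prop:explore}
If $\Sigma:=\sum_{n\ge0}1/\kappa_n$ is finite, then the conclusion of Theorem~\ref{thm:peierls}(1) holds with $2^\Sigma$ in place of $\mu$.
\end{prop}

\begin{proof}
For each finite set of edges $P$ that is not a cut, fix a shortest cycle $\gamma(P)$ that meets $P$ oddly, and let $\lambda(P)$ be its length. Given a sequence $(e_1,\dots,e_t)$ of distinct edges, write $P_s=\{e_1,\dots,e_s\}$ and $P_0=\emptyset$. Call the sequence \emph{admissible} if
\begin{itemize}
\item $e_1=e$,
\item no non-empty subset of $P_{t-1}$ is a cut, and
\item $e_{s+1}\in\gamma(P_s)$ for every $1\le s<t$.
\end{itemize}

Let $\Pi$ be a bond that contains $e$ and has at least $t$ edges. If $P_s\subseteq\Pi$ and $1\le s<t$, then no non-empty subset of $P_s$ is a cut. The cycle $\gamma(P_s)$ meets $P_s$ oddly and $\Pi$ evenly, so it contains an edge of $\Pi\setminus P_s$. By induction, $\Pi$ contains an admissible sequence. It remains to count admissible sequences.

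Fix an admissible sequence and an integer $n\ge0$. Suppose that $0\le s<s'<t$ and that $P_s$ and $P_{s'}$ are both $n$-cocycles. Then $P_{s'}\setminus P_s$ is an $n$-cocycle and is not a cut, so $s'-s\ge\kappa_n$. Since $P_0$ is an $n$-cocycle, it follows that
\[
\#\{1\le s<t:\lambda(P_s)>2^n\}\le t/\kappa_n.
\]
Every $\lambda\ge1$ satisfies $\log_2\lambda\le\#\{n\ge0:\lambda>2^n\}$. Summing over $n$ therefore gives
\begin{equation}\label{eq:entropy}
\prod_{s=1}^{t-1}\lambda(P_s)\le 2^{\Sigma t}.
\end{equation}
Now build a random sequence by setting $e_1=e$ and choosing $e_{s+1}$ uniformly from $\gamma(P_s)$, stopping early if $P_s$ is a cut or an edge is repeated. By \eqref{eq:entropy}, each admissible sequence of length $t$ is produced with probability at least $2^{-\Sigma t}$. There are thus at most $2^{\Sigma t}$ of them.
\end{proof}

The next lemma compares false cuts with local ones. Write $M(t)=\#\{m\ge3:h_m\le t\}$.

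\begin{lemma}\label{lem:doubling}
Let $P$ be an $n$-cocycle with $1\le|P|\le t$. Suppose that no non-empty subset of $P$ that lies in a ball of radius $2^{n-3}$ is a cut. Then
\[
n\le M(t)+4\lfloor\log_2t\rfloor+6.
\]
\end{lemma}

\begin{proof}
Let $W$ be the set of endpoints of edges of $P$. For $m\in\Z$ put $a_m=\min_{x\in W}|W\cap B(x,2^m)|$. This sequence is non-decreasing and takes values in $[1,2t]$. Let $I=\{3\le m\le n:h_m>t\}$. We claim that
\begin{equation}\label{eq:doubling}
a_m\ge2a_{m-4}\qquad\text{for every }m\in I.
\end{equation}

Fix $m\in I$ and $x\in W$, and let $Q$ be the set of edges of $P$ that lie in $B(x,2^{m-3})$. Then $Q$ is non-empty, so it is not a cut. Since $|Q|<h_m$, it is not an $m$-cocycle either. Choose a cycle of length at most $2^m$ that meets $Q$ oddly. This cycle meets $P$ evenly, so it contains an edge of $P\setminus Q$. That edge has an endpoint $y\in W$ with
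\[
2^{m-3}<d(x,y)\le2^{m-3}+2^{m-1}.
\]
The balls $B(x,2^{m-4})$ and $B(y,2^{m-4})$ are disjoint subsets of $B(x,2^m)$, which proves \eqref{eq:doubling}.

By \eqref{eq:doubling}, each residue class modulo $4$ contains at most $1+\lfloor\log_2t\rfloor$ elements of $I$. The lemma follows because $|I|\ge n-2-M(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peierls}]
A false cut on scale $n$ of minimal size contains no non-empty cut, since removing such a cut would leave a smaller false cut. Lemma~\ref{lem:doubling} therefore gives
\[
\#\{n\ge0:\kappa_n\le t\}\le M(t)+4\lfloor\log_2t\rfloor+7
\]
for every $t\ge1$. Divide by $t(t+1)$ and sum over $t$, using the identity $\sum_{t\ge k}\frac1{t(t+1)}=\frac1k$. We obtain
\[
\sum_{n\ge0}\frac1{\kappa_n}\le\sum_{m\ge3}\frac1{h_m}+4\sum_{j\ge1}2^{-j}+7=\log_2\mu.
\]
Part (1) now follows from Proposition~\ref{prop:explore}.

\medskip

We turn to part (2). Put $q=\mu(1-p)<1$, and call a bond \emph{closed} if all of its edges are closed. By part (1), a given edge belongs to a closed bond with at least $t$ edges with probability at most $q^t$. In particular, almost surely there is no infinite closed bond.

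Suppose that $C_1$ and $C_2$ are distinct infinite clusters, and let $U$ be the component of $X\setminus C_1$ that contains $C_2$. The complement of $U$ is connected, and every edge of $\partial U$ joins $U$ to $C_1$. Thus $\partial U$ is a closed bond, and it is infinite because $X$ is one-ended. Hence there is almost surely at most one infinite cluster.

To see that there is at least one, let $(x_i)_{i\in\Z}$ be a geodesic and write $e_i=\{x_i,x_{i+1}\}$. For $i\ge1$, let $\mathcal B_i$ be the set of finite bonds that contain $e_i$ and also contain $e_j$ for some $j<0$. Let $t_i$ be the least size of a member of $\mathcal B_i$. No member of $\mathcal B_i$ lies in a ball of radius $i/2$, so Lemma~\ref{lem:doubling} applies to it with $n=\lfloor\log_2i\rfloor+2$. This gives
\[
\log_2i\le M(t_i)+4\log_2t_i+5
\]
whenever $t_i$ is finite. Since $\sum_m1/h_m<\infty$, the numbers $M(t)$ are finite, and $M(t)/t\to0$ by dominated convergence. Hence $t_i/\log i\to\infty$ and $\sum_iq^{t_i}<\infty$. By the Borel--Cantelli lemma, almost surely only finitely many of the sets $\mathcal B_i$ contain a closed bond.

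Suppose that all clusters are finite, and let $\ell\ge1$. The union of the clusters of $x_{-\ell},\dots,x_\ell$ is a finite connected set. Its complement has a unique infinite component $U$, which is cofinite. Then $\partial U$ is a closed bond that belongs to $\mathcal B_i$ for some $i\ge\ell$. Since $\ell$ was arbitrary, the event that all clusters are finite has probability zero.
\end{proof}

\section{Splittings of finitely presented covers}\label{sec:algebra}

We now prove Theorem~\ref{thm:algebra}. Fix a group $G$ with finite generating set $S$.

A \textbf{model} is a triple $(\Gamma,T,\phi)$, where $\Gamma$ is a finitely generated group, $T$ is a splitting of $\Gamma$, and $\phi:\Gamma\to G$ is a homomorphism that is injective on every elliptic subgroup. A \textbf{lift} of a homomorphism $\alpha:\Lambda\to G$ to this model is a homomorphism $\theta:\Lambda\to\Gamma$ with $\phi\theta=\alpha$.

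We call a subgroup $H\le G$ \textbf{rigid} if it is the image of a homomorphism $\alpha:\Lambda\to G$, with $\Lambda$ finitely presented, such that every lift of $\alpha$ to every model has elliptic image. Every such lift then has the same kernel as $\alpha$. Finite subgroups are rigid, and so are conjugates of rigid subgroups. A model is \textbf{good} if $\phi$ maps each vertex stabilizer onto a rigid subgroup. By (S2), goodness depends only on the equivalence class of $T$.

\begin{prop}\label{prop:good}
If $G$ has no infinite locally finite subgroup, then there is a good model $(\Gamma,T,\phi)$ in which $\phi$ is an isomorphism.
\end{prop}

The idea is to start from the free group $F_S$ and repeatedly find a smallest piece of the current model on which $\phi$ is not injective. We show that the image of such a piece is rigid, so that the piece can be replaced by a single vertex. This may create new edges in the reduced splitting, but their groups are strictly larger than the groups of edges that disappeared. The hypothesis on $G$ then forces the process to stop.

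\subsection{Minimal factors have rigid images}

The first lemma says that, as far as lifts are concerned, a good model behaves as if it were finitely presented.

\begin{lemma}\label{lem:present}
Let $(\Gamma,T,\phi)$ be a good model and let $w\in\ker\phi$. There are a finitely presented group $\Lambda$ and a homomorphism $\alpha:\Lambda\to G$ with image $\phi(\Gamma)$ such that the following holds. For every lift $\theta$ of $\alpha$ to a model $(\Gamma',T',\phi')$, there is a homomorphism $\psi:\Gamma\to\Gamma'$ that maps elliptic subgroups to elliptic subgroups and satisfies
\[
\phi'\psi=\phi,\qquad\psi(\Gamma)=\theta(\Lambda),\qquad\psi(w)=1.
\]
\end{lemma}

\begin{proof}
For each vertex $v$ of the graph of groups, let $\alpha_v:\Lambda_v\to G$ witness the rigidity of $\phi(\Gamma_v)$, and identify $\Gamma_v$ with $\Lambda_v/\ker\alpha_v$. Since the graph and its edge groups are finite, $\Gamma$ is the quotient of $(\ast_v\Gamma_v)*F$ by finitely many relators, where $F$ is a free group of finite rank. Choose preimages in $(\ast_v\Lambda_v)*F$ of these relators and of $w$, and let $\Lambda$ be the quotient by them.

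The group $\Lambda$ is finitely presented. It maps onto $\Gamma/\ncl w$, with kernel normally generated by the images of the groups $\ker\alpha_v$. Let $\alpha$ be the composition of this map with the map to $G$ induced by $\phi$.

If $\theta$ is a lift of $\alpha$, then the composition $\Lambda_v\to\Lambda\to\Gamma'$ is a lift of $\alpha_v$. It therefore has elliptic image and kills $\ker\alpha_v$. Thus $\theta$ factors through $\Gamma/\ncl w$, and this gives $\psi$.
\end{proof}

A \textbf{factor} of a splitting $(\Gamma,T)$ is a vertex stabilizer $\Delta$ of some splitting $Y$ of $\Gamma$ in which all the vertex stabilizers of $T$ are elliptic. Taking $Y$ to be a point shows that $\Gamma$ is itself a factor. We always equip a factor with the splitting induced by $T$. We record three properties.

\begin{itemize}
\item[(F1)] \emph{A factor of a factor is a factor.} This follows by refining $Y$.
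\item[(F2)] \emph{There is a graph of groups $\bA$, equivalent to $T$, with a connected reduced subgraph of groups $\bB$ that is equivalent to the induced splitting of $\Delta$.} To obtain it, refine $Y$ at every vertex using a reduction of the splitting induced by $T$. In particular, a factor of a good model is again a good model.
\item[(F3)] \emph{No sequence of collapses applied to $\bA$ collapses an edge of $\bB$.} Indeed, loops remain loops. Any other edge of $\bB$ has a group that is properly contained in the groups of both endpoints, and collapses can only enlarge the groups at its endpoints.
\end{itemize}

\begin{lemma}\label{lem:minimal}
Let $(\Gamma,T,\phi)$ be a model in which $\phi$ is not injective. There is a factor $\Delta$ such that $\phi$ is not injective on $\Delta$ but is injective on every proper factor of $\Delta$.
\end{lemma}

\begin{proof}
Define the \emph{size} of a splitting by reducing it and recording four numbers: the number of edges of the quotient graph, its Betti number, the number of infinite vertex groups, and the sum of the orders of the finite vertex groups. This is well defined by Lemma~\ref{lem:invariance}. Order sizes lexicographically. By (F1), it suffices to show that a proper factor $\Delta$ of any splitting $(\Gamma,T)$ has smaller size than $(\Gamma,T)$. We can then choose a factor of least size among those on which $\phi$ is not injective.

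Take $\bB\subseteq\bA$ as in (F2), and reduce $\bA$ to $\bA^*$. By (F3), the map $\bB\to\bA^*$ is injective on edges. If it is bijective on edges then it is surjective on vertices. In that case the Betti number of $\bB$ is at most that of $\bA^*$, with equality only if the map is an isomorphism of graphs.

Suppose that it is an isomorphism of graphs. The edge groups agree. Each vertex group of $\bB$ is contained in the corresponding vertex group of $\bA^*$, and is equal to it if infinite, by (S2). So the size of $\bB$ is smaller unless all vertex groups agree, in which case $\Delta=\Gamma$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $(\Delta,T,\phi)$ be a good model. If $\phi$ is not injective, but is injective on every proper factor, then $\phi(\Delta)$ is rigid.
\end{lemma}

\begin{proof}
Choose $w\in\ker\phi$ with $w\ne1$, and let $\alpha$ be given by Lemma~\ref{lem:present}. Consider a lift of $\alpha$ to a model $(\Gamma',T',\phi')$ and the associated homomorphism $\psi:\Delta\to\Gamma'$. We must show that $\psi(\Delta)$ is elliptic. Suppose that it is not.

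Consider the pairs $(Y,f)$ such that $Y$ is a splitting of $\Delta$ in which the vertex stabilizers of $T$ are elliptic, and $f:Y\to T'$ is a $\psi$-equivariant map that takes vertices to vertices and each edge to an edge or a vertex. Such a pair exists: since $\psi$ preserves ellipticity, we may take $Y$ to be a subdivision of $T$. In any such pair, $\Delta$ is not elliptic in $Y$, so the vertex stabilizers of $Y$ are proper factors. Since $\phi'\psi=\phi$, it follows that
\begin{equation}\label{eq:injective}
\psi\text{ is injective on every vertex stabilizer of }Y.
\end{equation}

Restrict attention to the pairs with the fewest orbits of edges. In such a pair $f$ takes no edge to a vertex, since otherwise we could contract the orbit of that edge. By \eqref{eq:injective}, the edge stabilizers of $Y$ embed in edge stabilizers of $T'$, so their orders are bounded independently of the pair. We may therefore choose among these pairs one that maximizes the sum, over orbits of edges, of the order of the stabilizer.

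By \eqref{eq:injective}, the element $w$ fixes no vertex of $Y$. But $f(wy)=f(y)$ for all $y$, so $f$ is not injective. A locally injective map between trees is injective, so there are distinct edges $e_1,e_2$ with a common vertex $y$ and with $f(e_1)=f(e_2)$. Fold them as in (S6). There are two cases.
\begin{itemize}
\item If $e_1$ and $e_2$ lie in different orbits, then the number of orbits of edges drops. The folded edge has stabilizer $\langle\Delta_{e_1},\Delta_{e_2}\rangle$.
\item If $e_2=ge_1$, then $\psi(g)$ preserves $f(e_1)$ and so fixes both of its endpoints. This forces $gy=y$. The number of orbits is unchanged, and the folded edge has the strictly larger stabilizer $\langle\Delta_{e_1},g\rangle$.
\end{itemize}
In both cases the new stabilizer is a subgroup of $\Delta_y$ that $\psi$ maps into the stabilizer of $f(e_1)$. It is therefore finite by \eqref{eq:injective}. The other orbits of edges are unaffected. The folded tree thus belongs to a pair of the type considered, which contradicts the choice of $(Y,f)$.
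\end{proof}

\subsection{A decreasing complexity}

Assume in this subsection that $G$ has no infinite locally finite subgroup. Then $G$ has no infinite strictly increasing chain of finite subgroups. We may therefore assign an ordinal to each finite subgroup $E\le G$ by the recursion
\[
\rho(E)=\sup\{\rho(E')+1:E\lneq E'\le G,\ E'\text{ finite}\}.
\]
This function is invariant under conjugation, and a strictly larger finite subgroup receives a strictly smaller value.

Order the finite multisets of ordinals by listing them in non-increasing order and comparing lexicographically. This is a well-ordering. A multiset decreases if we delete at least one element and add finitely many elements, each smaller than some deleted element.

The \textbf{complexity} of a model is computed in any equivalent reduced graph of groups. It is the pair consisting of the Betti number of the graph and the multiset of the ordinals $\rho(\phi(\Gamma_e))$, one for each edge $e$. It is well defined by Lemma~\ref{lem:invariance}. Complexities are well-ordered lexicographically.

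\begin{proof}[Proof of Proposition~\ref{prop:good}]
The free action of $F_S$ on its Cayley tree gives a good model with $\phi$ surjective. Among all good models with $\phi$ surjective, choose one, $(\Gamma,T,\phi)$, of least complexity. Suppose for contradiction that $\phi$ is not injective.

Let $\Delta$ be a factor as in Lemma~\ref{lem:minimal}, and take $\bB\subseteq\bA$ as in (F2). By Lemma~\ref{lem:rigid}, $\phi(\Delta)$ is rigid. Form a graph of groups $\bA'$ by contracting $\bB$ to a single vertex and replacing its group $\Delta$ by the quotient $\phi(\Delta)$. The incident edge groups still embed, because $\phi$ is injective on finite subgroups. The map $\phi$ descends to the fundamental group of $\bA'$, giving a good model that maps onto $G$. We will show that it has smaller complexity.

If the graph underlying $\bB$ is not a tree, then the Betti number drops and we are done. So assume that it is a tree; the Betti number is then unchanged. This tree has at least one edge, because $\phi$ is not injective on $\Delta$. Since $\bB$ is reduced and has no loops,
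\begin{equation}\label{eq:strict}
\text{every vertex group of $\bB$ properly contains the group of an edge of $\bB$.}
\end{equation}

Choose a sequence of collapses that reduces $\bA$. Let $\mathcal F$ be the set of collapsed edges and $\mathcal E$ the set of surviving edges. By (F3), $\mathcal E$ contains the edge set $E(\bB)$ of $\bB$. The edges of $\mathcal F$ form a forest on the vertex set of $\bA$. By induction on the collapses, the fundamental group of each component of this forest equals the group of one of its vertices, which we call its root. For each vertex $x$ that is not a root, let $e_x\in\mathcal F$ be the first edge on the path from $x$ to its root. The group $\Gamma_x$ fixes both ends of a lift of this path to the Bass--Serre tree, so
\begin{equation}\label{eq:forest}
\Gamma_{e_x}=\Gamma_x.
\end{equation}

Now regard the edges $e_x$ with $x\notin\bB$ as edges of $\bA'$, oriented away from $x$. Each vertex has at most one outgoing edge, and the new vertex has none. A cycle among these edges would thus be a directed cycle avoiding the new vertex, hence a cycle in $\mathcal F$. So these edges form a forest in $\bA'$, and by \eqref{eq:forest} they can be collapsed one after another. It follows that $\bA'$ has a reduction whose edge set is contained in
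\[
\bigl(\mathcal E\setminus E(\bB)\bigr)\cup\{e_x:x\in\bB\text{ is not a root}\}.
\]
The images in $G$ of the edge groups have not changed. By \eqref{eq:strict} and \eqref{eq:forest}, each added edge $e_x$ has a smaller value of $\rho$ than some deleted edge in $E(\bB)$. Since $E(\bB)$ is non-empty, the complexity has decreased, a contradiction.
\end{proof}

To deduce Theorem~\ref{thm:algebra}, we turn splittings of $G_n$ into models. Let $T$ be a splitting of $G_n$, let $N$ be the kernel of $G_n\to G$, and let $K$ be the subgroup generated by the elliptic elements of $N$. Then $K$ is normal in $G_n$, and by (S5) the triple
\begin{equation}\label{eq:model}
(G_n/K,\ K\backslash T,\ G_n/K\to G)
\end{equation}
is a model. The pair $(G,S)$ is elliptically presented on scale $n$ exactly when the map in \eqref{eq:model} is injective for every $T$.

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
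Let $(\Gamma,T_0,\phi)$ be the model given by Proposition~\ref{prop:good}. Apply Lemma~\ref{lem:present} with $w=1$ to obtain a surjection $\alpha:\Lambda\to G$. For all large $n$, the map $\alpha$ factors through a surjection $\Lambda\to G_n$. Indeed, lift the images of the generators of $\Lambda$ to $F_S$. Only finitely many relations of $G$ are needed to ensure that these lifts satisfy the relators of $\Lambda$ and that each $s\in S$ is a word in them.

Fix such an $n$ and a splitting of $G_n$, and let $(\Gamma',T',\phi')$ be the model \eqref{eq:model}. The composition $\Lambda\to G_n\to\Gamma'$ is a surjective lift of $\alpha$. Lemma~\ref{lem:present} gives a surjection $\psi:\Gamma\to\Gamma'$ with $\phi'\psi=\phi$. Since $\phi$ is injective, so is $\phi'$.
\end{proof}

\subsection{Limits of splittings}

The other two cases of Theorem~\ref{thm:main} come from the limiting argument of Bestvina and Paulin \cite{Bestvina,Paulin}. Here we make no assumption on the finite subgroups of $G$.

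\begin{prop}\label{prop:limit}
Suppose that there are infinitely many scales on which $(G,S)$ is not elliptically presented. Then $G$ acts isometrically on an $\R$-tree without a global fixed point. Moreover, $G$ is amenable or contains a non-abelian free subgroup.
\end{prop}

\begin{proof}
For infinitely many $n$ there is a model $(\Gamma_n,T_n,\phi_n)$ of the form \eqref{eq:model} in which $\phi_n$ is not injective. In particular, $\Gamma_n$ is not elliptic. By (S1), some element of length at most $2$ acts hyperbolically, so
\[
\delta_n:=\inf_{x\in T_n}\max_{s\in S}d(x,sx)\ge1/2,
\]
where $x$ ranges over all points of the metric tree. Choose $x_n$ with $\max_sd(x_n,sx_n)\le2\delta_n$. Let $T_\infty$ be the limit of the pointed spaces $(T_n,d/\delta_n,x_n)$ along a non-principal ultrafilter on these values of $n$. This is an $\R$-tree on which $F_S$ acts, and each point is moved a distance at least $1$ by some generator. Each relation of $G$ holds in $\Gamma_n$ for all large $n$, so the action factors through $G$.

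Suppose that $G$ has no non-abelian free subgroup. A finitely generated group that acts on an $\R$-tree with no invariant point, end or pair of ends contains such a subgroup \cite[Section 2]{CM}. Hence a subgroup $G^+$ of index at most $2$ fixes an end of $T_\infty$.

Let $g_1,\dots,g_k\in F_S$ represent elements of $G^+$. Far out along a ray to the fixed end, each $g_i$ acts as a translation. Choose $c\ge1$ larger than all of the translation distances, and approximate a distant segment of the ray of length $101c$. We find an $n$ and a segment $J\subseteq T_n$ of length at least $100r$, where $r=c\delta_n$, whose endpoints are moved a distance at most $r$ by every $g_i^{\pm1}$.

Such an isometry moves every point of $J$ by at most $r$. It also maps the points of $J$ that are more than $r$ from both endpoints into $J$. It therefore acts on these points as a translation along $J$. Consequently all the commutators $[g_i,g_j]$ fix the points of $J$ that are more than $5r$ from both endpoints, and so they fix a common edge. They thus generate a finite subgroup of $\Gamma_n$, and hence of $G$.

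Since $g_1,\dots,g_k$ were arbitrary, $[G^+,G^+]$ is locally finite. It follows that $G$ is amenable.
\end{proof}

\section{Proof of the main theorems}\label{sec:wrap}

We begin with the uniform bound. Recall that every infinite, connected, locally finite, quasi-transitive graph contains a bi-infinite geodesic, obtained by centring long finite geodesics near a fixed vertex and taking a subsequential limit.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
We may assume that $\sum_{n\ge3}1/k_n<\infty$. Lemma~\ref{lem:lift} gives $h_n\ge k_n$ for all $n\ge3$, so the claim follows from Theorem~\ref{thm:peierls}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Note that $m\ge2$. Let $n_0\ge3$ be minimal with $2^{n_0}\ge2m$, so that $2^{n_0}\le4m$. For $n\ge n_0$, the elements $s$ and $st$ have finite order in $G_n$ for all $s,t\in S$. By (S1) and Stallings' theorem, the infinite groups $G$ and $G_n$ are then one-ended. Thus $\sum_{n\ge3}1/k_n\le n_0-3$, and Theorem~\ref{thm:uniform} gives $p_u\le1-2^{-n_0-8}\le1-2^{-10}/m$.
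\end{proof}

In the setting of Theorem~\ref{thm:main} we have not shown that the groups $G_n$ are one-ended. The next lemma shows that their ends, if there are several, produce no local false cuts.

\begin{lemma}\label{lem:nofalse}
If $n\ge3$ and $(G,S)$ is elliptically presented on scale $n$, then $\Cay(G,S)$ has no local false cut on scale $n$.
\end{lemma}

\begin{proof}
Suppose that $P$ is such a false cut. Let $D\subseteq G_n$ be as in Lemma~\ref{lem:lift}, and let $N$ be the kernel of $G_n\to G$. Since $\partial D$ is finite,
\begin{equation}\label{eq:almost}
\#\{y\in G_n:\mathbf 1_D(y)\ne\mathbf 1_D(ya)\}<\infty\qquad\text{for every }a\in G_n.
\end{equation}
For $x\in G_n$ and $g\in N$ we may therefore define
\[
\omega_x(g)=\sum_{u\in N}\bigl|\mathbf 1_D(ux)-\mathbf 1_D(ugx)\bigr|\pmod2,
\]
the sum being finite by \eqref{eq:almost} with $a=x^{-1}gx$. Reindexing the sum by $u\mapsto ug$ shows that $\omega_x(gg')=\omega_x(g)+\omega_x(g')$, so $\omega_x$ is a homomorphism from $N$ to $\Z/2\Z$.

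Let $\gamma$ be a cycle in $\Cay(G,S)$. It lifts to a path $\hat\gamma$ from some $x\in G_n$ to $gx$, where $g\in N$. The group $N$ acts simply transitively on the lifts of each edge, and $\partial D$ contains exactly one lift of each edge of $P$. Hence
\[
|\gamma\cap P|=\sum_{u\in N}|u\hat\gamma\cap\partial D|\equiv\omega_x(g)\pmod2.
\]
If every $\omega_x$ vanishes, then $P$ is a cut, which is the desired contradiction.

Since $G_n$ is finitely presented, Dunwoody's theorem gives a splitting of $G_n$ whose vertex stabilizers are finite or one-ended. By hypothesis, $N$ is generated by elements that are elliptic in this splitting. It thus suffices to show that $\omega_x(g)=0$ for each such element $g\in N$.

The element $a=x^{-1}gx$ lies in a vertex stabilizer $A$. Split the sum defining $\omega_x(g)$ according to the cosets $u\langle g\rangle$ in $N$. Each coset contributes the number of changes of value in the sequence
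\[
i\longmapsto\mathbf 1_D(ug^ix)=\mathbf 1_D(uxa^i).
\]
If $g$ has finite order, then the sequence is indexed cyclically and this number is even. If $g$ has infinite order, then $A$ is one-ended. By \eqref{eq:almost}, the set $\{b\in A:uxb\in D\}$ has finite edge boundary in a Cayley graph of $A$, so it is finite or cofinite in $A$. The sequence then has the same limit as $i\to\infty$ and as $i\to-\infty$, and again the number of changes is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $G$ is amenable. Then $p_u=p_c$ by \cite{BK,GKN}. A one-ended group has superlinear growth, so $p_c<1$ by \cite{DGRSY}.

Now suppose that $G$ is not amenable. Then $(G,S)$ is elliptically presented on all but finitely many scales. This follows from Theorem~\ref{thm:algebra} under condition (1), and from Proposition~\ref{prop:limit} under condition (2) or (3). By Lemma~\ref{lem:nofalse}, there is $n_0\ge3$ such that $h_n=\infty$ for all $n\ge n_0$. Theorem~\ref{thm:peierls} now shows that there is almost surely a unique infinite cluster for every $p>1-2^{-n_0-8}$.
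\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.}, 111:505--531, 1987.

\bibitem{BB} E.~Babson and I.~Benjamini. Cut sets and normed cohomology with applications to percolation. \emph{Proc. Amer. Math. Soc.}, 127:589--597, 1999.

\bibitem{BS} I.~Benjamini and O.~Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.}, 1:71--82, 1996.

\bibitem{Bestvina} M.~Bestvina. Degenerations of the hyperbolic space. \emph{Duke Math. J.}, 56:143--161, 1988.

\bibitem{BF} M.~Bestvina and M.~Feighn. Bounding the complexity of simplicial group actions on trees. \emph{Invent. Math.}, 103:449--469, 1991.

\bibitem{BH} S.~Bravyi and J.~Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.}, 111:200501, 2013.

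\bibitem{BK} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem{CMT} D.~Contreras, S.~Martineau and V.~Tassion. Supercritical percolation on graphs of polynomial growth. arXiv:2107.06326.

\bibitem{CM} M.~Culler and J.~W. Morgan. Group actions on $\R$-trees. \emph{Proc. London Math. Soc.}, 55:571--604, 1987.

\bibitem{DD} W.~Dicks and M.~J. Dunwoody. \emph{Groups acting on graphs}. Cambridge University Press, 1989.

\bibitem{DJKK} R.~Diestel, R.~W. Jacobs, P.~Knappe and J.~Kurkofka. Canonical graph decompositions via coverings. arXiv:2207.04855.

\bibitem{DKP} I.~Dumer, A.~A. Kovalev and L.~P. Pryadko. Thresholds for correcting errors, erasures, and faulty syndrome measurements in degenerate quantum codes. \emph{Phys. Rev. Lett.}, 115:050502, 2015.

\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.}, 169:3539--3563, 2020.

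\bibitem{Dunwoody} M.~J. Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.}, 81:449--457, 1985.

\bibitem{Folding} M.~J. Dunwoody. Folding sequences. \emph{Geom. Topol. Monogr.}, 1:139--158, 1998.

\bibitem{Locality} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983.

\bibitem{EH} P.~Easo and T.~Hutchcroft. Uniform finite presentation for groups of polynomial growth. \emph{Discrete Analysis}, 2025:1.

\bibitem{EST} P.~Easo, F.~Severo and V.~Tassion. Counting minimal cutsets and $p_c<1$. \emph{Forum Math. Pi}, 13, 2025.

\bibitem{Forester} M.~Forester. Deformation and rigidity of simplicial group actions on trees. \emph{Geom. Topol.}, 6:219--267, 2002.

\bibitem{GKN} A.~Gandolfi, M.~S. Keane and C.~M. Newman. Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. \emph{Probab. Theory Related Fields}, 92:511--527, 1992.

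\bibitem{Guirardel} V.~Guirardel. Actions of finitely generated groups on $\R$-trees. \emph{Ann. Inst. Fourier}, 58:159--211, 2008.

\bibitem{GL} V.~Guirardel and G.~Levitt. Deformation spaces of trees. \emph{Groups Geom. Dyn.}, 1:135--181, 2007.

\bibitem{HT} T.~Hutchcroft and M.~Tointon. Non-triviality of the phase transition for percolation on finite transitive graphs. arXiv:2104.05607.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge University Press, 2016.

\bibitem{LS} R.~Lyons and O.~Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.}, 27:1809--1836, 1999.

\bibitem{OpenAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, 2026. Available at \texttt{github.com/openai/math}.

\bibitem{Paulin} F.~Paulin. Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels. \emph{Invent. Math.}, 94:53--80, 1988.

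\bibitem{Scott} G.~P. Scott. Finitely generated 3-manifold groups are finitely presented. \emph{J. London Math. Soc.}, 6:437--440, 1973.

\bibitem{Serre} J.-P. Serre. \emph{Trees}. Springer, 1980.

\bibitem{Stallings} J.~Stallings. \emph{Group theory and three-dimensional manifolds}. Yale University Press, 1971.

\bibitem{Swarup} G.~A. Swarup. Delzant's variation on Scott complexity. arXiv:math/0401308.

\bibitem{Timar} \'A.~Tim\'ar. Cutsets in infinite graphs. \emph{Combin. Probab. Comput.}, 16:159--166, 2007.

\end{thebibliography}

\end{document}
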